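# Admissible representations of all noncompact classical groups of infinite rank, and their classification under permutation symmetry alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nessonov classified the representations of $GL(\infty,\mathbb C)$, $Sp(2\infty,\mathbb C)$ and $O(2\infty,\mathbb C)$ that are admissible with respect to the unitary subgroup. We treat all ten noncompact classical groups of infinite rank, their finite products and their Heisenberg extensions. We assume admissibility only with respect to the group of even permutation matrices. Every such factor representation is of type I and comes from an infinite tensor power of an arbitrary vector in a Weil representation. As a consequence we obtain the full admissible dual of each of Olshanski's ten noncompact pairs of infinite rank.

## 1. Known and new results

Olshanski [O] developed the theory of admissible representations of infinite-dimensional pairs $(G,K)$. There are ten noncompact pairs of infinite rank, listed in §2.1. He constructed representations from the Weil representation and Howe duality, and conjectured a classification in infinite rank (see the introduction of [Nb]). The best completeness results known to me are the following.

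* The spherical representations, those with a $K$-fixed vector, are classified by Nessonov [N1], Olshanski [O] and Pickrell [P]. See [Nr, §1.4].
* Nessonov [N2] classified all admissible factor representations of the three complex groups, and of the motion groups of $GL(\infty,\mathbb C)$.
* Nessonov [N3] classified the $U(\infty)$-spherical representations of $GL(\infty)$ over a finite-dimensional complex algebra.

This paper goes further in two directions.

1. **All ten groups.** Theorem 3 classifies the $K$-admissible factor representations of all ten pairs and determines all equivalences. I know of no previous completeness theorem for the seven non-complex pairs.
2. **A much weaker hypothesis.** Theorem 1 replaces $K$ by the countable group of even permutations. This is new also for the complex groups, and the resulting dual has functional parameters. Theorem 2 deduces the classification for every subgroup containing $SO(\infty)$.

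Pairs of compact type and covering groups are not treated.

The proof does not use the classification of spherical functions. Its key step is that permutation symmetry forces finite rank in the sense of Howe (§3).

Several ideas are borrowed. Self-similarity and asymptotic spherical functions come from [O, N2], where the commutant theorem for Gaussian vectors also appears. The use of a Heisenberg subgroup follows [N2] and the rank theory of Howe and Li [H1, L]. Step 4 of Proposition 9 is the quantum de Finetti argument of [S, HM]. Lemma 4 uses a variant of the radial isotropic position of Barthe and Forster [B, F].

## 2. Statements

Representations are unitary, act on separable Hilbert spaces, and are continuous on each Lie group of the inductive system. Hilbert inner products are written $(\cdot|\cdot)$, and $[n]=\{1,\dots,n\}$.

### 2.1. The groups

Let $R$ be a finite-dimensional semisimple real algebra with an involution $*$, and let $\varepsilon=\pm1$. On matrices, $*$ includes transposition. Let $\tau$ be the real trace of the regular representation of $R$, extended to matrices by summing over the diagonal. The form $\tau(ab)$ is symmetric and nondegenerate, and $\tau(a^*)=\tau(a)$.

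For a finite index set $J$ put
$$G_J=\{g\in GL_{2|J|}(R):g^*\eta g=\eta\},\qquad \eta=\begin{pmatrix}0&1\\-\varepsilon&0\end{pmatrix}.$$
For countable $J$, take the union over finite subsets. Write $G=G_{\mathbb N}$, $G_n=G_{[n]}$ and $G_{>n}=G_{\mathbb N\setminus[n]}$.

The ten classical cases are as follows, where $D=\mathbb R,\mathbb C,\mathbb H$. The last column is explained in §2.2. Other algebras $R$ give all finite products of these groups.

| $R$, $*$ | $\varepsilon$ | $G_n$ | $K_n$ | $U(V)$ |
|---|---|---|---|---|
| $\mathbb R$, id | $+$ | $Sp(2n,\mathbb R)$ | $U(n)$ | $O(p,q)$ |
| $\mathbb C$, conjugation | $+$ | $U(n,n)$ | $U(n)^2$ | $U(p,q)$ |
| $\mathbb H$, conjugation | $+$ | $O^*(4n)$ | $U(2n)$ | $Sp(p,q)$ |
| $\mathbb R$, id | $-$ | $O(n,n)$ | $O(n)^2$ | $Sp(2m,\mathbb R)$ |
| $\mathbb H$, conjugation | $-$ | $Sp(n,n)$ | $Sp(n)^2$ | $O^*(2m)$ |
| $\mathbb C$, id | $+$ | $Sp(2n,\mathbb C)$ | $Sp(n)$ | $O(m,\mathbb C)$ |
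| $\mathbb C$, id | $-$ | $O(2n,\mathbb C)$ | $O(2n)$ | $Sp(2m,\mathbb C)$ |
| $D\times D^{op}$, swap | $+$ | $GL(2n,D)$ | $U(2n,D)$ | $GL(m,D)$ |

Put
$$\mathbf m(a)=\begin{pmatrix}a&0\\0&a^{*-1}\end{pmatrix},\qquad \mathbf n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}\quad(b^*=\varepsilon b).$$
The elements $\mathbf n(b)\in G_J$ form an abelian group $N_J$. Through $\mathbf m$ we embed in $G_J$ the group $\mathrm{Alt}(J)$ of finitary even permutations. In the same way $\mathrm{Alt}=\mathrm{Alt}(\mathbb N)\subset SO(\infty)\subset G$.

Let $I,J$ be disjoint, and let $a,b$ be finitely supported $I\times J$ matrices, padded with zeros to be square. For $z=(a,b)$ put
$$\mathbf u(z)=\exp\begin{pmatrix}a&b+\varepsilon b^*\\0&-a^*\end{pmatrix}\in G_{I\cup J}.$$
Then $\mathbf u(a,0)=\mathbf m(1+a)$ and $\mathbf u(0,b)=\mathbf n(b+\varepsilon b^*)$. With $d=b'a^*-ba'^*$ and $g\in G_J$,
$$\mathbf u(z)\mathbf u(z')=\mathbf n\big(\tfrac12(d+\varepsilon d^*)\big)\,\mathbf u(z+z'),\qquad g\,\mathbf u(z)g^{-1}=\mathbf u(zg^{-1}).\tag{1}$$
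In particular, $\mathbf u(0,b)$ is conjugate to $\mathbf u(b,0)$ by $\eta\in G_F$, for a large finite $F\subset J$.

Let $Q_{I,J}$ be the group generated by $G_J$, $N_I$ and all $\mathbf u(z)$. It contains $N_{I\cup J}$, and $N_I$ is central in it.

Fix a finite set $I_0$ disjoint from $\mathbb N$, and put
$$\mathbb I=I_0\cup\mathbb N,\qquad \Gamma_J=Q_{I_0,J},\qquad \Gamma=\Gamma_{\mathbb N}.$$
**The main case is $I_0=\emptyset$, where $\Gamma=G$.** Nonempty $I_0$ gives Heisenberg extensions of $G$, and covers Nessonov's motion groups. The groups $\Gamma_F$ and $\Gamma_{F'}$ commute when $F\cap F'=\emptyset$.

**Definition.** Let $L\subset G$ be a subgroup. A representation of $\Gamma$ is *$L$-admissible* if the vectors fixed by $L\cap G_{>n}$ for some $n$ are dense.

### 2.2. The representations

Let $V$ be a finitely generated right $R$-module, possibly zero, with a nondegenerate form satisfying
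$$\langle va,wb\rangle=a^*\langle v,w\rangle b,\qquad \langle v,w\rangle^*=\varepsilon\langle w,v\rangle .$$
Let $U(V)$ be its isometry group. It acts unitarily on each $L^2(V^n)$.

Elements of $V^n$ are rows. For two rows, $\langle v,w\rangle$ is the matrix $(\langle v_i,w_j\rangle)$, and $\beta(v,w)=\tau\langle v,w\rangle$. Right multiplication by $G_n$ on $V^n\oplus V^n$ preserves the real symplectic form
$$\{(x,y),(x',y')\}=\beta(x,y')-\beta(x',y).$$
The Weyl operators on $L^2(V^n)$ are
$$W(x,y)\zeta(v)=e^{i\beta(v+x/2,\,y)}\zeta(v+x).$$
They satisfy $W(w)W(w')=e^{i\{w,w'\}/2}W(w+w')$. For $g\in G_n$, the Weil operator $\omega(g)$ is the unitary determined up to a scalar by
$$\omega(g)W(w)\omega(g)^{-1}=W(wg^{-1}).\tag{2}$$

A *lift* is a choice of these scalars making $\omega$ a representation of each $G_n$, compatibly with $\omega(g)\mapsto\omega(g)\otimes1$. Two lifts differ by a character of $G$. We use two standard facts about dual pairs [H2, K].

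* The operators $\omega(g)$ commute with $U(V)$.
* The Weil representation of $G_n$ can be made linear unless a real symplectic factor is paired with $O(p,q)$, $p+q$ odd.

Characters of $G_n$ extend to $G_{n+1}$ for $n\ge3$. So lifts exist outside this exceptional case.

Fix $v^0\in V^{I_0}$. For any row $v$ indexed by $I$, the matrix $d$ in (1) satisfies
$$\tau(\langle v,v\rangle d)=\{vz,vz'\}.\tag{3}$$
Hence a lift extends to $\Gamma_{[n]}$ by setting $\omega(\mathbf u(z))=W(v^0z)$, and $\omega(\mathbf n(b))=e^{i\tau(\langle v^0,v^0\rangle b)/2}$ on $N_{I_0}$.

Let $E_n\subset GL_n(R)$ be generated by the elementary matrices, and let $X(v)$ be the Gram matrix of the row $(v^0,v)$. For $a\in E_n$ and $\mathbf n(b)\in N_{I_0\cup[n]}$,
$$\omega(\mathbf m(a))\zeta(v)=\zeta(va),\qquad \omega(\mathbf n(b))\zeta(v)=e^{i\tau(X(v)b)/2}\zeta(v).\tag{4}$$
Indeed, on $(\bigcup E_n)\ltimes N_{\mathbb N}$ these formulas hold up to a character by (2), and that group is perfect. The remaining cases follow from the definition of the extension. In particular, even permutations act by permuting the factors of $L^2(V)^{\otimes n}$.

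A **datum** is a tuple $\mathfrak d=(V,v^0,\omega,f)$, where $\omega$ is a lift and $f\in L^2(V)$ is *any* unit vector. An isomorphism of data is an isometry matching $v^0$, $\omega$ and the line $\mathbb Cf$.

A datum defines a representation $\omega_f$ of $\Gamma$ on the infinite tensor product
$$\mathcal H_f=\bigotimes_{j\in\mathbb N}\big(L^2(V),f\big).$$
Put
$$H=\{h\in U(V):hv^0=v^0\},\qquad C=\{h\in H:hf\in\mathbb Cf\}.$$
The group $C$ acts on $\mathcal H_f$ by $\kappa(h)=\bigotimes_j\big((hf|f)^{-1}h\big)$, commuting with $\omega_f$. For an irreducible representation $\rho$ of $C$, let $T_{\mathfrak d,\rho}$ be the representation of $\Gamma$ on $\mathrm{Hom}_C(\rho,\mathcal H_f)$.

### 2.3. The theorems

**Theorem 1.**

(a) *The group $C$ is compact. Every $T_{\mathfrak d,\rho}$ is nonzero, irreducible and $\mathrm{Alt}$-admissible.*

(b) *$T_{\mathfrak d,\rho}\cong T_{\mathfrak d',\rho'}$ if and only if some isomorphism $\mathfrak d\to\mathfrak d'$ carries the class of $\rho$ to that of $\rho'$.*

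(c) *Every $\mathrm{Alt}$-admissible factor representation of $\Gamma$ is a multiple of some $T_{\mathfrak d,\rho}$.*

**Theorem 2.** *Let $SO(\infty)\subset L\subset G$. The $L$-admissible factor representations of $\Gamma$ are exactly the multiples of those $T_{\mathfrak d,\rho}$ for which $\omega_f(L)$ fixes $f^{\otimes\infty}$. In that case $f=ce^{-q}$, where $q$ is a complex-valued quadratic form on $V$ with positive definite real part.*

Now let $G$ be one of the ten groups in the table. Let $a\mapsto\bar a$ be the usual conjugation on each factor of $R$, and let $\theta$ be the automorphism $\theta(a)=\bar a^*$. The unitary subgroup is $K=\{g\in G:\bar g^{\,t}g=1\}$.

A *Cartan structure* on $V$ is a real-linear map $\Theta$ such that
$$\Theta(va)=(\Theta v)\theta(a),\qquad \Theta^2=\varepsilon,\qquad (v,w):=\beta(v,\Theta w)\text{ is a Euclidean product}.$$
Cartan structures exist and are conjugate under $U(V)$ (Lemma 10). Fix one space $V$ in each isometry class, and one $\Theta$ on it.

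Let $K(V)$ be the centralizer of $\Theta$ in $U(V)$. Let $\mathfrak p(V)$ be the space of symmetric $R$-linear operators anticommuting with $\Theta$. These give the Cartan decomposition of $U(V)$. For $A\in\mathfrak p(V)$ with $\|A\|<1$, define the unit vector
$$f_A(v)=c_A\exp\Big(-\tfrac12\big(v,\sqrt{1-A^2}\,v\big)+\tfrac i2(v,Av)\Big).$$
Call a lift *normalized* if $K$ fixes $f_0^{\otimes\infty}$.

**Theorem 3.** *Let $(G,K)$ be one of the ten pairs.*

(a) *In the first three rows of the table, a normalized lift exists if and only if $p=q$. In the other rows it always exists. It is unique, except for twists by $|\det|^{is}$, $s\in\mathbb R$, when $G=GL(\infty,D)$.*

(b) *The $K$-admissible factor representations of $\Gamma$ are exactly the multiples of the $T_{\mathfrak d,\rho}$ with $\omega$ normalized and $f=f_A$. Here*
$$C=\{k\in K(V):kv^0=v^0,\ kA=Ak\}.$$
*Two of these irreducible representations are equivalent if and only if they have the same $V$ and $\omega$, and their triples $(v^0,A,\rho)$ are $K(V)$-conjugate.*

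The case $R=\mathbb C$, $*=\mathrm{id}$, $I_0=\emptyset$ recovers Theorem 0.4 of [N2], with a different normalization of $A$. For $R=\mathbb C\times\mathbb C$, Nessonov's motion group is a quotient of $\Gamma$. The representations that factor through it are those with $v^0\cdot(0,1)=0$, which recovers his Theorem 0.3.

## 3. Permutation symmetry forces finite rank

Write $d_{TV}$ for the total variation distance between laws, that is, the supremum over events of the difference of probabilities.

**Lemma 4.** *Let $Y,Y'$ be independent with law $\mu$ on $\mathbb R^{\mathbb N}$, and put*
$$d_\mu(t)=d_{TV}\big((Y+tY',Y'),(Y,Y')\big).$$
*If $d_\mu(t_j)\to0$ for some sequence $t_j$ strictly decreasing to $0$, then $\mu$ is carried by a finite-dimensional subspace.*

*Proof.* Let $M$ be a finite-dimensional subspace. The events $\{Y+t_jY'\in M,\ Y'\notin M\}$ are pairwise disjoint, and their probabilities tend to $\mu(M)(1-\mu(M))$. Thus $\mu(M)\in\{0,1\}$.

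Suppose that $\mu(M)=0$ for all such $M$. We show that $d_\mu(t)\ge\frac12$ for $0<t\le1$, which is a contradiction.

Fix $k\ge1$. Almost surely, $k+1$ independent samples are linearly independent. For large $l$, their projections to $\mathbb R^l$ are dependent with probability less than $(2k)^{-k-1}$. So the projected law $\nu$ satisfies $\nu(M)<1/(2k)$ whenever $\dim M\le k$. By compactness of the Grassmannian there is $\delta\in(0,1)$ with
$$\nu\{y:\operatorname{dist}(y,M)\le\delta|y|\}\le\frac1{2k}\qquad\text{whenever }\dim M=k.$$

For symmetric matrices $0<P\le1$ put
$$\Phi(P)=\int_{y\ne0}\log\frac{Py\cdot y}{|y|^2}\,d\nu(y)-\frac1k\log\det P.$$
Let $p_1\le\dots\le p_l\le1$ be the eigenvalues of $P$, and let $M$ be spanned by the first $k$ eigenvectors. The ratio in the integral is always at least $p_1$. It is at least $\delta^2p_{k+1}$ outside a set of measure at most $1/(2k)$. Also $\det P\le p_1p_{k+1}^k$. Therefore
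$$\Phi(P)\ge2\log\delta-\frac1{2k}\log p_1,$$
so $\Phi$ attains its minimum at some $P$.

Let $e$ be a unit vector. Compare $P$ with $P^{1/2}(1-s\,ee^t)P^{1/2}$ and differentiate at $s=0+$. This gives
$$\int\cos^2(P^{1/2}y,e)\,d\nu(y)\le\frac1k,$$
where a cosine involving the zero vector is taken to be $0$.

Let $\tilde Y,\tilde Y'$ be the images of $Y,Y'$ under projection followed by $P^{1/2}$. Then $\mathbb E\cos^2(\tilde Y,\tilde Y')\le1/k$. Hence the event $|\cos(\tilde Y,\tilde Y')|\ge t/4$ has probability at most $16/(kt^2)$.

With probability at least $\frac12-\frac1{2k}$ we have $|\tilde Y|\le|\tilde Y'|$ and $\tilde Y'\neq0$. If also $|\cos(\tilde Y,\tilde Y')|<t/4$, then
$$\cos(\tilde Y+t\tilde Y',\tilde Y')\ge\frac{3t/4}{2}>\frac t4.$$
Thus $d_\mu(t)\ge\frac12-\frac1{2k}-\frac{32}{kt^2}$. Let $k\to\infty$. ∎

Let $\pi$ be an $\mathrm{Alt}$-admissible representation of $\Gamma$. By the spectral theorem and Kolmogorov's extension theorem, there is a projection-valued measure $\mathsf E$ on the space of all $\mathbb I\times\mathbb I$ matrices $X=\varepsilon X^*$ such that
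$$\pi(\mathbf n(b))=\int e^{i\tau(Xb)/2}\,d\mathsf E(X).$$
A unit vector $\xi$ gives $X$ the law $(\mathsf E(\cdot)\xi|\xi)$. If $\mathbf m(a)\in\Gamma$, then $a^*Xa$ has the law given by $\pi(\mathbf m(a))^{-1}\xi$. So $X\mapsto a^*Xa$ preserves $\mathsf E$-null sets, and
$$d_{TV}(a^*Xa,X)\le2\|\pi(\mathbf m(a))\xi-\xi\|.\tag{5}$$
Write $X_{AB}$ for the submatrix with row set $A$ and column set $B$.

**Lemma 5.** *Let $A\subset\mathbb I$, and let $J\subset\mathbb N\setminus A$ be infinite. For $\mathsf E$-almost every $X$, the real span of the columns $X_{Aj}$, $j\in J$, is finite-dimensional and contains $X_{Ak}$ for every $k\notin A$.*

*Proof.* By density it suffices to use the law given by a unit vector fixed by some $\mathrm{Alt}(\mathbb N\setminus[n])$. Fix $k\notin A$. List the columns $X_{Aj}$ with $j\in J\setminus([n]\cup\{k\})$ as $Y_1,Y_2,\dots$. Their joint law is invariant under even permutations, so the sequence is exchangeable.

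Take distinct $i,j\notin A$ with $j\in\mathbb N$, and put $a=1+te_{ij}$. On the rows in $A$, the map $X\mapsto a^*Xa$ adds $t$ times column $i$ to column $j$. By (5), its effect on the law tends to zero in total variation as $t\to0$.

By de Finetti's theorem, the $Y_j$ are conditionally independent with a common random law $\mu$, which is a function of $(Y_j)_{j\ge3}$. Consequently
$$\mathbb E\,d_\mu(t)=d_{TV}\big((Y_1+tY_2,Y_2,Y_3,\dots),(Y_1,Y_2,Y_3,\dots)\big)\longrightarrow0.$$
Along some sequence $t_j\downarrow0$ we have $d_\mu(t_j)\to0$ almost surely. By Lemma 4, $\mu$ is almost surely carried by a finite-dimensional subspace. Hence $M=\operatorname{span}(Y_2,Y_3,\dots)$ is almost surely finite-dimensional and contains $Y_1$.

Adding $tX_{Ak}$ to $Y_1$ now gives $\Pr(Y_1+tX_{Ak}\in M)\to1$ as $t\to0$. For $t\ne0$ this probability equals $\Pr(X_{Ak}\in M)$, which is therefore $1$. ∎

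Let $\operatorname{rk}X_{AB}$ be the real dimension of the right $R$-module generated by the columns. It is the rank of the real bilinear form $\tau(p^*X_{AB}q)$ on finitely supported columns $p,q$. So it equals $\operatorname{rk}X_{BA}$, and it is the supremum of the ranks of finite submatrices.

**Proposition 6.** *For every infinite $I\subset\mathbb I$, the measure $\mathsf E$ is carried by*
$$\mathcal X_I=\{X:\operatorname{rk}X=\operatorname{rk}X_{II}<\infty\}.$$

*Proof.* Choose disjoint infinite sets $I_1,I_2\subset I\cap\mathbb N$. By Lemma 5, $\operatorname{rk}X_{I_2I_1}<\infty$ almost everywhere.

Let $F\subset\mathbb I$ be finite. Choose disjoint $A,B\subset\mathbb N$ of size $|F|$, and $n$ with $F\cup A\cup B\subset I_0\cup[n]$. Put $I_1'=I_1\setminus[n]$ and $I_2'=I_2\setminus[n]$. Two applications of Lemma 5 give, almost everywhere,
$$\operatorname{rk}X_{AB}\le\operatorname{rk}X_{AI_2'}=\operatorname{rk}X_{I_2'A}\le\operatorname{rk}X_{I_2'I_1'}.$$

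Consider real matrices $a$ indexed by $I_0\cup[n]$ whose $I_0$-columns are those of the identity. If $a$ is invertible, then $\mathbf m(a)\in\Gamma$, and $X\mapsto a^*Xa$ does not change $X_{I_2'I_1'}$. So, for almost every $X$,
$$\operatorname{rk}(a^*Xa)_{AB}\le\operatorname{rk}X_{I_2'I_1'}$$
for all rational invertible $a$ of this form. By lower semicontinuity of rank, the inequality holds for all $a$ of this form, including singular ones.

Let the columns of $a$ indexed by $A$ be the basis vectors indexed by $F$, and likewise for $B$. Then $(a^*Xa)_{AB}=X_{FF}$. As $F$ was arbitrary,
$$\operatorname{rk}X\le\operatorname{rk}X_{I_2I_1}\le\operatorname{rk}X_{II}\le\operatorname{rk}X.\qquad∎$$

## 4. Intertwiners

For finite $F$ put $\mathcal A_F=B(L^2(V^F))$, and write $\mathcal A_n=\mathcal A_{[n]}$. Let $\mathcal A$ be the union of these algebras under the embeddings $a\mapsto a\otimes1$. Its natural representation $\lambda_f$ on $\mathcal H_f$ is irreducible, and $\omega_f=\lambda_f\circ\omega$.

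In this section $n,k\ge\dim_{\mathbb R}V+3$. Let $\Omega_n\subset V^n$ be the set of rows that generate $V$. We use three elementary facts.

* $\Omega_n$ is open, has full measure, and is a single $E_n$-orbit. On each simple factor of $R$, this is the transitivity of the special linear group on matrices of full row rank with more columns than rows.
* $H$ acts freely and properly on $\Omega_n$. Indeed, if $v_j$ and $h_jv_j$ converge in $\Omega_n$, then $h_j$ converges to a surjective endomorphism.
* Two generating rows of nondegenerate spaces with the same Gram matrix $X$ differ by a unique isometry. Both spaces are the quotient of a free module by $\ker X$.

By properness, matrix coefficients of $H$ on $L^2(V^n)$ vanish at infinity. Applied to $f^{\otimes n}$, this shows that $C$ is compact.

**Lemma 7.** *The operators (4) generate the von Neumann algebra $\mathcal A_n^H$ of all operators commuting with $H$.*

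*Proof.* Fix $v\in\Omega_n$. Let $E_v\subset E_X$ be the stabilizers in $E_n$ of $v$ and of $X(v)$. By the facts above, the equation $va=h(a)v$ identifies $E_X/E_v$ with $H$.

By induction in stages, the representation (4) of $E_n\ltimes N_{I_0\cup[n]}$ is induced from $E_X\ltimes N_{I_0\cup[n]}$. The inducing representation is the right regular representation of $H$ times the character defined by $X(v)$.

Mackey's imprimitivity theorem identifies the commutant of this induced representation with the commutant of the inducing one. The latter is generated by the left translations of $H$, which correspond to the action of $H$ on $L^2(V^n)$. Now take commutants. ∎

**Proposition 8.** *If there is a nonzero intertwiner $\omega_f\to\omega'_{f'}$, then the two data are isomorphic. Moreover $\omega_f(\Gamma)'=\kappa(C)''$.*

*Proof.* Let $S\ne0$ be an intertwiner. The spectral measure of $N_{I_0\cup[n]}$ in $\omega_f$ is carried by $X(\Omega_n)$. This set must meet its counterpart for the second datum. So we may assume $V'=V$ and $v'^0=v^0$.

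Formulas (4) do not depend on the lift. By Lemma 7,
$$S\lambda_f(a)=\lambda_{f'}(a)S\qquad\text{for all }a\in\mathcal A_n^H\text{ and all }n.\tag{6}$$

The space fixed by $\mathrm{Alt}(\mathbb N\setminus[n])$ in $\mathcal H_f$ is $L^2(V^n)\otimes f^{\otimes\infty}$. To see this, take a vector in $L^2(V^l)\otimes f^{\otimes\infty}$ and move the indices $n+1,\dots,l$ to infinity. The resulting vectors converge weakly to its projection onto $L^2(V^n)\otimes f^{\otimes\infty}$. So a fixed vector orthogonal to that space is zero.

Thus $S$ intertwines the projections onto these spaces and induces an operator $S_n\in\mathcal A_n$.

Take $u,u'\in C_c(\Omega_k)$ and $b\in\mathcal A_n$, and let $t=(\cdot\,|u')u$. By properness, $\sup_v\int_H|u(h^{-1}v)|\,dh<\infty$ for left Haar measure. The Cauchy–Schwarz inequality then gives
$$\int_H|(\zeta|hu)|^2dh\le\|u\|_1\int_H\!\int|\zeta(v)|^2\,|u(h^{-1}v)|\,dv\,dh\le c_u\|\zeta\|^2.\tag{7}$$
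The same bound holds for vector-valued $\zeta$. Hence the weak integral
$$a=\int_Hh(b\otimes t)h^{-1}\,dh$$
defines an element of $\mathcal A_{n+k}^H$. Insert it in (6) and compress to the fixed spaces. With $\phi(\zeta)=(t\zeta^{\otimes k}|\zeta^{\otimes k})$ we obtain
$$\int_H\phi(h^{-1}f)\,S_n\,hbh^{-1}\,dh=\int_H\phi(h^{-1}f')\,hbh^{-1}\,S_n\,dh.\tag{8}$$

Let $\mathcal F$ be the span of all these functions $\phi$, over all $k$, viewed as functions on lines in $L^2(V)$. It is closed under conjugation. It is closed under products, by taking tensor products of the $u$'s. Since $C_c(\Omega_k)$ is dense in $L^2(V^k)$, it separates lines and vanishes nowhere. By properness and (7), each function $h\mapsto\phi(h^{-1}f)$ lies in $C_0(H)\cap L^1(H)$, and likewise for $f'$.

If $\mathbb Cf'$ is not in the $H$-orbit of $\mathbb Cf$, put $\mathcal Y=(C\backslash H)\sqcup(C'\backslash H)$, where $C'$ is the stabilizer of $\mathbb Cf'$. Otherwise arrange that $f'=f$, and put $\mathcal Y=C\backslash H$. In both cases $\mathcal F$ is dense in $C_0(\mathcal Y)$ by the Stone–Weierstrass theorem.

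Choose $\phi_0\in\mathcal F$ with $\phi_0(f)\ne0$. Since $\phi_0$ is integrable, (8) extends to all functions $\phi_0\psi$ with $\psi\in C_0(\mathcal Y)$. Let these run through an approximate delta function at the base point of $C\backslash H$.

In the first case, $b=1$ gives $S_n=0$ for all $n$, a contradiction.

So $f'=f$, and we get $S_nb=bS_n$ for every $b\in\mathcal A_n^C$. As this holds for all large $n$, the operator $S$ commutes with $\lambda_f(\mathcal A^C)$. That algebra is weakly dense in $\kappa(C)'$, by averaging over $C$. Hence $S\in\kappa(C)''$.

In particular $S$ commutes with $\omega_f$. Writing $\omega'=\chi\omega$ for a character $\chi$, we get $\chi(g)S=S$ for all $g$. So $\omega'=\omega$. ∎

**Proof of Theorem 1(a) and (b).** The representation $\omega_f$ is clearly $\mathrm{Alt}$-admissible, and so are its subrepresentations. By Proposition 8,
$$\mathcal H_f\cong\bigoplus_\rho T_{\mathfrak d,\rho}\otimes\rho,\tag{9}$$
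and the nonzero $T_{\mathfrak d,\rho}$ are irreducible and pairwise inequivalent. The compact group $C$ acts freely on $\Omega_n$, so $L^2(V^n)$ is a multiple of its regular representation. Thus every $\rho$ occurs. Part (b) follows from (9) and the first assertion of Proposition 8. ∎

## 5. Completeness

Let $J$ be the set of even positive integers, $I=\mathbb I\setminus J$, and $Q=Q_{I,J}$. Then $Q\subset\Gamma$, and $Q$ contains both $N_{\mathbb I}$ and $\Gamma_J$. Identify $\Gamma$ with $\Gamma_J$ by the relabelling $\iota(j)=2j$.

**Proposition 9.** *Let $\sigma$ be an irreducible representation of $Q$ whose $N_{\mathbb I}$-spectral measure $\mathsf E$ is carried by $\mathcal X_I$. Suppose that $\mathrm{Alt}(J\setminus F_0)$ fixes a unit vector $\xi$, for some finite $F_0$. Then $\sigma|_{\Gamma_J}\cong\omega_f$ for some datum.*

*Proof.* **Step 1: the space $V$.** The central subgroup $N_I$ acts by scalars. So $X_{II}$ is almost everywhere a constant matrix $x$ of finite rank.

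Let $R^{(I)}$ be the module of finitely supported columns. Put $V=R^{(I)}/\ker x$, with the form $p^*xq$. The images of the basis vectors form a generating row $v_I$ with Gram matrix $x$. Let $v^0$ be its part indexed by $I_0$.

Suppose $X\in\mathcal X_I$ and $X_{II}=x$. The image of $R^{(I)}$ in $R^{(\mathbb I)}/\ker X$ surjects onto $V$. Since $\operatorname{rk}X=\operatorname{rk}x$, that image is the whole quotient and is isomorphic to $V$. So $X$ is the Gram matrix of $(v_I,v_J)$ for a unique $v_J=v_J(X)\in V^J$. It is determined by linear equations, so it is Borel in $X$. Consequently
$$\sigma(\mathbf u(0,b))=\int e^{i\beta(v_J,\,v_Ib)}\,d\mathsf E,\qquad \sigma(\mathbf n(b'))=\int e^{i\tau(\langle v_J,v_J\rangle b')/2}\,d\mathsf E\quad(\mathbf n(b')\in N_J).\tag{10}$$

**Step 2: Weyl operators.** By (1) and (3),
$$\sigma(\mathbf u(z))\sigma(\mathbf u(z'))=e^{i\{v_Iz,\,v_Iz'\}/2}\,\sigma(\mathbf u(z+z')).$$
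If $v_Ib=0$, then $\sigma(\mathbf u(0,b))=1$ by (10), and $\sigma(\mathbf u(b,0))=1$ by conjugacy. So $\sigma(\mathbf u(z))$ depends only on $v_Iz$.

Every finitely supported element of $V^J\oplus V^J$ has the form $v_Iz$, with $z$ depending linearly on it. Index the algebra $\mathcal A$ by finite subsets of $J$. The Stone–von Neumann theorem gives a unital representation $\Lambda$ of $\mathcal A$, normal and faithful on each $\mathcal A_F$, with
$$\Lambda(W(v_Iz))=\sigma(\mathbf u(z)).$$

By the first formula in (10) and uniqueness of spectral measures, $\Lambda$ sends multiplication by $\phi$ to $\int\phi(v_J)\,d\mathsf E$. By the second formula, $\sigma(\mathbf n(b'))$ is the image under $\Lambda$ of the multiplication operator in (4).

**Step 3: the action of $G_J$.** For $g\in G_F$, with $F\subset J$ finite, choose any Weil operator $\omega(g)\in\mathcal A_F$. Put
$$c(g)=\Lambda(\omega(g))^{-1}\sigma(g).$$
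By (1) and (2), $c(g)$ commutes with $\Lambda(\mathcal A)$. So $c$ is a projective representation of $G_J$, and the elements $g$ with $c(g)$ scalar form a normal subgroup.

By Step 2 this subgroup contains $N_J$. Each $\mathbf m(1+te_{ij})$ with distinct $i,j\in J$ is conjugate in $G_J$ to an element of $N_J$, by the remark after (1). So the subgroup contains all $\mathbf m(a)\in G_J$ with $a$ real of determinant $1$. In particular it contains $\mathrm{Alt}(J)$.

Let $g,g'\in G_F$. Choose $s\in\mathrm{Alt}(J)$ with $sF\cap F=\emptyset$, and put $g''=sg's^{-1}$. Then $\sigma(g)$ commutes with $\sigma(g'')$. Also $\omega(g)$ commutes with $\omega(g'')$, since they act on different tensor factors. Hence $c(g)$ commutes with $c(g'')$, which is a scalar multiple of $c(g')$.

Thus each $c(g)$ commutes with all of $\sigma(Q)$, and is scalar by Schur's lemma. Absorb these scalars into $\omega$. Since $\Lambda$ is normal and faithful on each $\mathcal A_F$, this makes $\omega$ a lift, and
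$$\sigma|_{\Gamma_J}=\Lambda\circ\omega.$$
Also $\sigma(Q)\subset\Lambda(\mathcal A)$, so $\Lambda$ is irreducible.

**Step 4: the vector $f$.** Consider the pure state $\psi(a)=(\Lambda(a)\xi|\xi)$. Let $F\supset F_0$ be finite, $j\in J\setminus F$, $b\in\mathcal A_F$ and $a\in\mathcal A_{\{j\}}$. Choose $s_k\in\mathrm{Alt}(J\setminus F)$ with $s_k(j)\to\infty$.

Every weak limit point of $\Lambda(s_kas_k^{-1})$ commutes with $\Lambda(\mathcal A)$, so it is scalar. Evaluating at $\xi$ shows that the scalar is $\psi(a)$. Therefore
$$\psi(ba)=\lim_k\psi(b\,s_kas_k^{-1})=\psi(b)\psi(a).$$
So $\psi$ is the product of a normal state on $\mathcal A_{F_0}$ and copies of one density matrix $\varrho$ on the other factors.

A 3-cycle in $J\setminus F_0$ fixes $\xi$, and its expectation in this product state is $\operatorname{Tr}\varrho^3$. Hence $\operatorname{Tr}\varrho^3=1$, and $\varrho$ is the projection onto a unit vector $f$.

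It follows that $\psi$ is a countable convex combination of vector states of $\lambda_f$. Being pure, it is one of them. Thus $\Lambda\cong\lambda_f$. ∎

**Proof of Theorem 1(c).** Let $\pi$ be an $\mathrm{Alt}$-admissible factor representation of $\Gamma$.

*Decomposition.* Write
$$\pi|_Q=\int^\oplus\sigma_y\,d\nu(y)$$
with $\sigma_y$ irreducible, using a maximal abelian subalgebra of the commutant [D, §8.5]. This is legitimate because $Q$ is a countable union of Lie groups: disintegrate each one and discard countably many null sets.

The spectral measure of $N_{\mathbb I}$ disintegrates accordingly. By Proposition 6, it is carried by $\mathcal X_I$ in almost every fibre.

Choose a countable dense set of vectors, each fixed by some $\mathrm{Alt}(\mathbb N\setminus[n])$. In almost every fibre their values span a dense subspace, and each value is fixed by the corresponding countable group $\mathrm{Alt}(J\setminus[n])$. So Proposition 9 applies. For almost every $y$, the restriction $\sigma_y|_{\Gamma_J}$ is the representation attached to some datum $\mathfrak d_y$.

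*The datum is constant.* Let $g\in\Gamma_F$ with $F\subset J$ finite, and let $s_k\in\mathrm{Alt}(J)$ move $F$ to infinity. In any $\omega_f$, the operators of $s_kgs_k^{-1}$ converge weakly to the scalar
$$\varphi(g)=(\omega_f(g)f^{\otimes\infty}|f^{\otimes\infty}).$$
Let $\varphi_y$ be this function for $\mathfrak d_y$. By dominated convergence, $\pi(s_kgs_k^{-1})$ converges weakly to multiplication by $\varphi_y(g)$.

The limit lies in $\pi(\Gamma)''$. It commutes with $\pi(\Gamma)$, because each element of $\Gamma$ commutes with $s_kgs_k^{-1}$ for large $k$. Since $\pi$ is a factor representation, the limit is scalar.

Apply this to a countable set that is dense in every $\Gamma_F$. Outside a null set, all the continuous positive definite functions $\varphi_y$ coincide. Any two of the corresponding representations then share a cyclic subrepresentation. By Proposition 8 their data are isomorphic to a single datum $\mathfrak d$.

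A direct integral of representations equivalent to a fixed one is a multiple of it [D, §8.1]. So $\pi|_{\Gamma_J}$ is a multiple of $\omega_f$.

*Self-similarity.* If $\xi$ is fixed by $\mathrm{Alt}(\mathbb N\setminus[n])$, put $\Sigma\xi=\pi(s)\xi$, where $s\in\mathrm{Alt}$ agrees with $\iota$ on $[n]$. This is independent of $s$ and $n$, and extends to an isometry.

For $g\in\Gamma_{[n]}$, the vector $\pi(g)\xi$ is fixed by the same subgroup, and $sgs^{-1}=\iota(g)$. Hence $\Sigma\pi(g)=\pi(\iota(g))\Sigma$.

So $\pi$ embeds in a multiple of $\omega_f$. By (9), a factor representation with this property is a multiple of one $T_{\mathfrak d,\rho}$. ∎

## 6. Gaussian vectors and the ten pairs

**Proof of Theorem 2.** Since $\mathrm{Alt}\subset L$, Theorem 1 applies to every $L$-admissible factor representation.

Suppose that $T_{\mathfrak d,\rho}$ is $L$-admissible. Then some $L\cap G_{>n}$ fixes a nonzero vector of $\mathcal H_f$. By the proof of Proposition 8, this vector has the form $\zeta\otimes f^{\otimes\infty}$ with $\zeta\in L^2(V^n)$. So $L\cap G_{>n}$ fixes $f^{\otimes\infty}$. Every element of $L$ is $\mathrm{Alt}$-conjugate into $L\cap G_{>n}$, so $L$ fixes $f^{\otimes\infty}$.

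Conversely, if $L$ fixes $f^{\otimes\infty}$, then $L\cap G_{>n}$ fixes all of $L^2(V^n)\otimes f^{\otimes\infty}$. So $\omega_f$ is $L$-admissible.

The last assertion is Maxwell's characterization of Gaussians. By (4), $f\otimes f$ is $SO(2)$-invariant. In real coordinates $x_\alpha$ on $V$, this gives the identity of distributions
$$\sum_\alpha x_\alpha f\otimes\partial_\alpha f=\sum_\alpha\partial_\alpha f\otimes x_\alpha f.$$
The functions $x_\alpha f$ are linearly independent. Pairing the first variable with dual test functions gives $\partial_\alpha f=\sum_\gamma M_{\alpha\gamma}x_\gamma f$ for a complex matrix $M$. Substituting back shows that $M$ is symmetric. So $f=c\,e^{x^tMx/2}$, and $f\in L^2$ forces $\operatorname{Re}M<0$. ∎

From now on $G$ is one of the ten groups. Call a map $Y$ *semilinear* if $Y(va)=(Yv)\theta(a)$.

**Lemma 10.** *If $Y$ is semilinear and $\beta(v,Yw)$ is a Euclidean product, then $Y(\varepsilon Y^2)^{-1/2}$ is a Cartan structure. Cartan structures exist and form one $U(V)$-orbit.*

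*Proof.* Since $\beta$ is $\varepsilon$-symmetric, the transpose of $Y$ for the given product is $\varepsilon Y$. So $\varepsilon Y^2$ is positive definite and $R$-linear. The first assertion follows.

The module $V$ is a sum of copies of $\mathbb R$, $\mathbb C$ or $\mathbb H$. It therefore has a Euclidean product with $(va,w)=(v,w\bar a)$. Writing this product as $\beta(v,Yw)$ gives a semilinear $Y$, which proves existence.

Let $\Theta,\Theta'$ be Cartan structures. Then $P=\Theta^{-1}\Theta'$ is $R$-linear, and it is positive definite for the product defined by $\Theta$. The equation $\Theta'^2=\Theta^2$ gives $P\Theta=\Theta P^{-1}$. Hence $P^{1/2}\in U(V)$ and $\Theta'=P^{-1/2}\Theta P^{1/2}$. ∎

**Proof of Theorem 3.** We first find the Gaussians $f$ for which $K$ preserves the line $\mathbb Cf^{\otimes\infty}$.

An element $g\in G_n$ is unitary exactly when $\theta(g)=\eta g\eta^{-1}$, with $\theta$ applied entrywise. Regard $g$ as an $n\times n$ matrix of $2\times2$ blocks. Then $K_n$ is the group of unitary matrices over the algebra
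$$\mathfrak B=\{b\in M_2(R):\theta(b)=\eta b\eta^{-1}\}.$$
This algebra is generated by $\eta$ and the matrices $\operatorname{diag}(a,\theta(a))$. The blocks of elements of $K_2$ span $\mathfrak B$, as one sees by differentiating $\exp t(be_{12}-\bar b^{\,t}e_{21})$.

Write a Gaussian as $f=c\,e^{i\beta(v,Zv)/2}$ with $Z=Z_1+iZ_2$. Here both forms $\beta(v,Z_jw)$ are real and symmetric, and the second is positive definite.

The complexified generators of the Weyl operators are $\partial_x+i\beta(v,y)$. Those annihilating $f$ form the space
$$\ell=\{(x,-Zx):x\in V\otimes_{\mathbb R}\mathbb C\}.$$
The line $\mathbb Cf^{\otimes n}$ is the joint kernel of $\ell^n$. By (2), $K$ preserves $\mathbb Cf^{\otimes\infty}$ if and only if $\ell\,\mathfrak B\subset\ell$. In terms of the generators of $\mathfrak B$, this says that $Z$ is semilinear and $Z^2=-\varepsilon$. Equivalently, $Z_1$ and $Z_2$ are semilinear and
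$$Z_1Z_2=-Z_2Z_1,\qquad Z_1^2-Z_2^2=-\varepsilon.$$

By Lemma 10, $\Theta=Z_2(\varepsilon Z_2^2)^{-1/2}$ is a Cartan structure, and it anticommutes with $Z_1$. So $A=\Theta^{-1}Z_1$ is $R$-linear, symmetric, and anticommutes with $\Theta$. The second equation becomes $\varepsilon Z_2^2=1-A^2$. Thus $\|A\|<1$ and
$$Z=\Theta\big(A+i\sqrt{1-A^2}\big).$$
Conversely, every such pair $(\Theta,A)$ gives a solution $Z$, and is recovered from it by the formulas above.

This bijection is $U(V)$-equivariant. By Lemma 10 we may move $\Theta$ to the fixed Cartan structure. Then $f$ is proportional to $f_A$, and the remaining freedom is exactly $K(V)$.

The group $K$ acts on $f_A^{\otimes\infty}$ by a character $\delta$. On each compact group $K_n$ this character depends continuously on $A$, so it is independent of $A$. Thus $K$ fixes $f_A^{\otimes\infty}$ exactly when $\omega$ is normalized. Part (b) now follows from Theorems 1 and 2.

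For (a), note that a lift can be normalized if and only if its character $\delta$ extends to $G$. Outside the first three rows of the table, lifts exist and every character of $K$ extends:

* $Sp(\infty)$ has no nontrivial characters.
* Characters of $O(\infty)$ and $O(\infty)^2$ factor through the component group, which is also the component group of $G$.
* The character $\det^k$ of $U(\infty)$ extends to $GL(\infty,\mathbb C)$ as $(\det/|\det|)^k$.

In the first three rows, the matrices with real entries form a subgroup $Sp(2n,\mathbb R)\subset G_n$. The real form $\beta$ has signature $(ep,eq)$, where $e=\dim_{\mathbb R}R$. On this subgroup, $\omega$ is the tensor product of $ep$ copies of the basic oscillator representation and $eq$ copies of its conjugate. So its subgroup $U(n)$ acts on $f_0^{\otimes n}$ by $\det^{\pm e(p-q)/2}$. Hence $p=q$ is necessary.

If $p=q$, a lift exists and $\delta$ is trivial on this $U(n)$. There are three cases.

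* For $Sp(2n,\mathbb R)$, this says that $\delta=1$.
* For $O^*(4n)$, the group $U(n)$ embeds in $K_n=U(2n)$ by $k\mapsto k\oplus k$. So again $\delta=1$.
* For $U(n,n)$, it embeds in $U(n)^2$ by $k\mapsto(k,\bar k)$. So $\delta$ is a power of $\det k_1\det k_2$, which extends to $G$.

Finally, two normalized lifts differ by a character of $G$ that is trivial on $K$. For $GL(\infty,D)$ these characters are the $|\det|^{is}$. In the other seven cases $G=K\,[G,G]$, so the character is trivial. ∎
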